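# Semi-negative holomorphic sectional curvature: splitting, closed flats, and two conjectures of Lang

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact Kähler manifold carrying an arbitrary Hermitian metric of semi-negative holomorphic sectional curvature. We prove that its universal cover splits off a flat factor isometrically, and that a finite étale cover is a flat torus bundle over a canonically polarized manifold. The proof does not use abundance. For real-analytic Kähler metrics we also prove a closing theorem for complex flats. It yields two conjectures of Lang in this class: $X$ is Kobayashi hyperbolic if and only if it receives no nonconstant map from a complex torus, and $X$ is of general type if and only if the images of all such maps lie in a proper subvariety.

## 1. Introduction

Let $X$ be a connected compact complex manifold of dimension $n$, and let $H_h$ be the holomorphic sectional curvature of the Chern connection of a Hermitian metric $h$. Let $n-r_h$ be the minimum, over $x\in X$, of the largest dimension of a subspace of $T_xX$ on which $H_h$ vanishes. Heier, Lu and Wong [HLW, Conjecture 4.3] conjectured that $\kappa(X)\ge r_h$ if $X$ is projective, $h$ is Kähler and $H_h\le0$.

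The model examples are submanifolds of complex tori. For these, theorems of Ueno, Green [Gr] and Kawamata [Ka] show that subtori are the only obstruction both to general type and to hyperbolicity. We derive such statements from the curvature condition alone.

If $X$ is Kähler and $H_h\le 0$, then $X$ has no rational curves and $K_X$ is nef. This follows from Mori's theorem for projective $X$. It is proved in [TY] for Kähler $h$, and in general in [Ta, Theorem 1.1], using work of Ou and Cao–Höring. Let $\nu$ be the numerical dimension of $K_X$.

**Theorem A.** *Let $X$ be a compact Kähler manifold and $h$ any smooth Hermitian metric on $X$ with $H_h\le0$. Put $m=n-\nu$.*

1. *The universal cover $(\widetilde X,h)$ is holomorphically isometric to a product $\mathbb C^m\times(Y,h_Y)$.*
2. *A finite étale cover of $X$ is a flat principal bundle, under a compact torus $\mathbb T=\mathbb C^m/\Lambda$, over a projective manifold with ample canonical bundle. Its fibres are the images of the slices $\mathbb C^m\times\{y\}$. If $X$ is projective, a further finite étale cover is biholomorphic to $\mathbb T\times N'$ with $K_{N'}$ ample.*
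3. *$K_X$ is semiample, $\kappa(X)=\nu\ge r_h$, and $X$ carries a Kähler metric with $\operatorname{Ric}\le0$. If $h$ is Kähler, $\kappa(X)$ is the maximal rank of $\operatorname{Ric}(h)$.*

The second theorem has its main content when $K_X$ is already ample. For an entire curve $f$ in $(X,g)$ and a Borel set $S\subset X$, write
$$T_f(r,S)=\int_1^r\frac{ds}{s}\int_{\{|z|<s\}\cap f^{-1}(S)}f^*g .$$

**Theorem B.** *Let $(X,g)$ be a compact Kähler manifold with $g$ real-analytic and $H_g\le0$. There is a closed complex analytic subset $Z\subset X$ with the following properties.*

1. *$Z$ contains the image of every nonconstant holomorphic map from a compact complex torus. Moreover, $Z\ne X$ if and only if $X$ is of general type.*
2. *If there is a holomorphic isometric immersion $\mathbb C^k\to X$ with $k\ge1$, then a flat compact complex torus of dimension at least $k$ immerses holomorphically and totally geodesically in $X$.*
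3. *The following are equivalent: $X$ is Kobayashi hyperbolic; $Z=\emptyset$; every holomorphic map from a compact complex torus to $X$ is constant. In particular, $X$ is hyperbolic if all its subvarieties are of general type.*
4. *For every nonconstant entire curve $f$ and every open $U\supset Z$, we have $T_f(r,X\setminus U)=o(T_f(r,X))$ as $r\to\infty$ outside a set of finite measure.*

Parts 1 and 3 are, for this class, Lang's conjecture on the special set and his conjectural criterion for hyperbolicity [La]. Part 4 is a Green–Griffiths statement in measure. We do not prove that entire curves are contained in $Z$, and we do not prove Theorem B for merely smooth metrics.

### Previous results

For Kähler metrics, $K_X$ is ample if $H<0$ [WY, TY], or if $H$ is quasi-negative [DT]. Wan [Wa] extended the quasi-negative case to Hermitian metrics on Kähler manifolds. These results are the case $r_h=n$ of Theorem A.

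With flat directions, splitting was known for Kähler metrics of semi-negative *bisectional* curvature [WZ, Li]. For Kähler metrics with $H\le0$ on projective manifolds, Heier, Lu, Wong and Zheng [HLWZ] proved the product decomposition assuming abundance. A proof of abundance has recently been announced [O2]. Granting it, that case of Theorem A, and with it the conjecture of [HLW], follows from [HLW, HLWZ]. Our proof is independent of [O2]. It requires neither projectivity nor any condition on the torsion of $h$.

Kobayashi's conjecture that hyperbolicity implies ampleness of $K_X$ is proved in the preprints [O1, QT2]. The latter also shows that subvarieties of a compact hyperbolic manifold are of general type. Theorem B gives the opposite implication of Lang's conjecture, about which those results and abundance say nothing. Parts 1 and 3 extend the theorems of Kawamata and Green for submanifolds of tori.

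Part 2 is a complex counterpart of the closing theorem of Bangert and Schroeder [BS] for analytic metrics of nonpositive *sectional* curvature. We borrow their idea of studying the analytic set of all flats. The convexity of distance functions available in their setting is absent here.

**Remark.** Theorem A fails for non-Kähler manifolds. Let $\Gamma\subset SL_2(\mathbb R)\times SL_2(\mathbb C)$ be an irreducible torsion-free cocompact lattice, and let $X=\Gamma\backslash(\mathbb H\times SL_2(\mathbb C))$. The product of the Poincaré metric and a left-invariant metric has $H\le0$. A pluricanonical form is bounded, hence constant along $SL_2(\mathbb C)$. It therefore vanishes, because $\Gamma$ projects densely to $SL_2(\mathbb R)$. Thus $\kappa(X)=-\infty$.

Sections 2–5 prove Theorem A. The main step, Proposition 3.3, shows that an integrated Schwarz inequality becomes an equality along the Wu–Yau family of metrics. Sections 6–7 prove Theorem B.

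## 2. A torsion-free connection

Write $T=T^{1,0}X$, and identify Hermitian forms with real $(1,1)$-forms. Unlabelled norms refer to $h$. Let $D$ be the connection on $T$ with $D^{0,1}=\bar\partial$ and Christoffel symbols
$$\Gamma^p_{ik}=\tfrac12h^{p\bar q}(\partial_ih_{k\bar q}+\partial_kh_{i\bar q}).$$
It is torsion-free and satisfies
$$D_ih_{k\bar l}=-D_kh_{i\bar l}.\tag{2.1}$$
Hence its geodesics have constant $h$-speed, and $D$ is complete. The $(1,1)$-part of its curvature,
$$\Theta(u,\bar w)v=-u^i\bar w^jv^k(\partial_{\bar j}\Gamma^p_{ik})\partial_p,$$
is symmetric in $u,v$. Our hypothesis says that
$$q(v):=-h(\Theta(v,\bar v)v,v)=-H_h(v)|v|^4\ge0.$$
The polarization of $q$ is
$$Q(u,\bar w,v,\bar y)=-\tfrac12\big[h(\Theta(u,\bar w)v,y)+h(\Theta(u,\bar y)v,w)\big].\tag{2.2}$$
If $h$ is Kähler, $-Q$ is its curvature tensor.

**Lemma 2.1.** *Suppose $q(v)=0$. Then $Q(v,\bar v,v,\cdot)=0$, and the Hermitian form $w\mapsto Q(v,\bar v,w,\bar w)$ is semipositive. For $s,s',s''$ in its kernel,*
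$$Q(s,\bar v,\cdot,\bar v)=0,\qquad Q(v,\bar s,s',\bar s'')=0.$$

*Proof.* Expand $q(v+w)\ge0$ in $w$. The linear part vanishes, and the quadratic part
$$4Q(v,\bar v,w,\bar w)+2\operatorname{Re}Q(w,\bar v,w,\bar v)$$
is semipositive. Adding its values at $w$ and $iw$ shows that the Hermitian form is semipositive. For $s$ in the kernel, the quadratic part vanishes at $s$ and $is$, so both vectors lie in its null space. This gives the first identity. The cubic part $4\operatorname{Re}Q(v,\bar s,s,\bar s)$ must then vanish on the kernel, and polarization gives the second. ∎

We use matrix notation. A semipositive element of $T_x\otimes\overline{T_x}$ is written $P=ee^*=\sum e_a\otimes\bar e_a$, where $e=(e_1,\dots,e_n)\in\operatorname{Hom}(\mathbb C^n,T_x)$. Put
$$Q(ee^*,ff^*)=\sum_{a,b}Q(e_a,\bar e_a,f_b,\bar f_b),\qquad Q(P)=Q(P,P).$$
By Berger's averaging formula, $Q(P)$ is a positive multiple of the mean of $q(e\xi)$ over $|\xi|=1$. So $Q(P)\ge0$, with equality exactly when $q$ vanishes on $\operatorname{im}P$.

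The next identity is due to Qin and Tian [QT1]; see also [Wa].

**Lemma 2.2.** *Let $g$ be Kähler, $P=g^{-1}$ and $A=D-\nabla^g$. Put $|A|^2=\sum|A(e_a,e_b)|_h^2$ for a $g$-unitary frame $e$. Then*
$$\int_X\big(|A|^2+Q(P)+\operatorname{tr}(P\operatorname{Ric}(g)Ph)\big)\,g^n=0.$$

*Proof.* We have $\Theta(u,\bar w)v=R^g(u,\bar w)v-(\nabla^g_{\bar w}A)(u,v)$. By (2.2) and the symmetry of $\Theta$,
$$-Q(P)=\sum h(\Theta(e_a,\bar e_a)e_b,e_b)=\operatorname{tr}(P\operatorname{Ric}(g)Ph)-\sum(\nabla^g_{\bar a}A^p_{ab})h_{p\bar b}.$$
Integrate the last term by parts. Since $A$ is symmetric and $\frac12(\nabla^g_ah_{b\bar p}+\nabla^g_bh_{a\bar p})=A^q_{ab}h_{q\bar p}$, it contributes $\int|A|^2g^n$. ∎

## 3. The limit of the Wu–Yau metrics

Fix a Kähler form $\omega$ and put $\alpha=2\pi c_1(K_X)$. Since $\alpha$ is nef, the Aubin–Yau theorem gives, for $0<\varepsilon\le1$, Kähler metrics $g_\varepsilon$ with
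$$\varepsilon g_\varepsilon=\varepsilon\omega-\operatorname{Ric}(\omega)+i\partial\bar\partial\varphi_\varepsilon,\qquad(\varepsilon g_\varepsilon)^n=e^{\varphi_\varepsilon}\omega^n.\tag{3.1}$$
These are the metrics of [WY], rescaled. They satisfy $\operatorname{Ric}(g_\varepsilon)=\varepsilon(\omega-g_\varepsilon)$ and $[g_\varepsilon]=[\omega]+\alpha/\varepsilon$. Set
$$P_\varepsilon=g_\varepsilon^{-1},\quad A_\varepsilon=D-\nabla^{g_\varepsilon},\quad\tau_\varepsilon=\operatorname{tr}_h(\varepsilon g_\varepsilon),\quad\mu_\varepsilon=\frac{g_\varepsilon^n}{\int g_\varepsilon^n}=\rho_\varepsilon\omega^n.$$
Constants $C$ are independent of $\varepsilon$, and we pass freely to subsequences $\varepsilon\to0$.

The functions $\log\rho_\varepsilon$ are $C\omega$-plurisubharmonic, and $\int\rho_\varepsilon\omega^n=1$. By the standard compactness theorem, used in the same way in [DT], they are uniformly bounded above, bounded in $W^{1,1}$, and converge almost everywhere to a finite limit. Thus $\rho_\varepsilon\le C$ and $\rho_\varepsilon\to\rho>0$ almost everywhere. Put $\mu=\rho\,\omega^n$.

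Since $\alpha^\nu[\omega]^m>0$ and $\alpha^{\nu+1}=0$, computing intersection numbers gives
$$\int\operatorname{tr}(P_\varepsilon\omega)\,d\mu_\varepsilon\to m,\qquad\int\operatorname{tr}(P_\varepsilon\operatorname{Ric}(\omega))\,d\mu_\varepsilon\to0,\qquad\int\tau_\varepsilon\,d\mu_\varepsilon\le C.\tag{3.2}$$
The last bound also uses $\rho_\varepsilon\le C$. Lemma 2.2 becomes
$$\frac1\varepsilon\int\big(|A_\varepsilon|^2+Q(P_\varepsilon)\big)d\mu_\varepsilon=\int\big(\operatorname{tr}(P_\varepsilon h)-\operatorname{tr}(\omega P_\varepsilon hP_\varepsilon)\big)d\mu_\varepsilon.\tag{3.3}$$
In particular,
$$\int|P_\varepsilon|^2d\mu_\varepsilon\le C,\qquad\int\big(|A_\varepsilon|^2+Q(P_\varepsilon)\big)d\mu_\varepsilon\le C\varepsilon.\tag{3.4}$$
We will improve the second bound to $o(\varepsilon)$.

### A limiting measure on frames

Let $\mathcal E=\operatorname{Hom}(\mathbb C^n,T)$. Let $\lambda_\varepsilon$ be the probability measure on the $g_\varepsilon$-unitary frames given by $\mu_\varepsilon$ and Haar measure. By (3.4), $\int|e|^4d\lambda_\varepsilon\le C$. Hence $\lambda_\varepsilon$ converges weakly, together with its second moments, to a $U(n)$-invariant probability measure $\lambda$. This measure has finite fourth moment and projects to $\mu$. Let $\Omega=\operatorname{supp}\lambda$.

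On $\mathcal E$ consider the $D$-horizontal fields
$$L_a=e_a^i\Big(\partial_i-\sum_b\Gamma^p_{ik}e^k_b\frac{\partial}{\partial e^p_b}\Big).$$
Their real and imaginary parts are complete, because $D$ is complete. The analogous fields $L_a^\varepsilon$ for $g_\varepsilon$ are tangent to the unitary frame bundle and divergence-free for $\lambda_\varepsilon$. They satisfy $[L^\varepsilon_a,L^\varepsilon_b]=0$, since $g_\varepsilon$ is Kähler.

On the unitary frame bundle, $L_a-L_a^\varepsilon$ is vertical with norm at most $|A_\varepsilon|$. By (3.4), $\int L_af\,d\lambda=0$ for all $f\in C_c^\infty(\mathcal E)$. So the flows of $\operatorname{Re}L_a$ and $\operatorname{Im}L_a$ preserve $\lambda$ and $\Omega$.

**Lemma 3.1.** *Put $G_{ab}=h(e_a,e_b)$. At every $e\in\Omega$:*

*(a) $q$ vanishes on $\operatorname{im}e$;*

*(b) $\Theta(e_a,\bar e_b)e_c=0$;*

*(c) $L_cG_{ab}=\bar L_cG_{ab}=0$.*

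*Proof.* By (3.4), $\int Q(ee^*)\,d\lambda=0$. This gives (a).

For $g_\varepsilon$-unitary frames, the Kähler symmetries give $\sum_bR^{g_\varepsilon}(e_a,\bar e_b)e_c\wedge e_b=0$. Hence, componentwise in a holomorphic chart,
$$\sum_b\Theta(e_a,\bar e_b)e_c\wedge e_b=-\sum_b\bar L^\varepsilon_b\big(A_\varepsilon(e_a,e_c)\wedge e_b\big).$$
Multiply by a test function and integrate by parts against $\lambda_\varepsilon$. The right side is $O\big(\int(|A_\varepsilon|+|A_\varepsilon|^2)d\mu_\varepsilon\big)$, which tends to $0$. So the left side vanishes on $\Omega$.

Using the $U(n)$-action, assume that $e_1,\dots,e_r$ are nonzero and $h$-orthogonal and that the other $e_b$ vanish. Fix $a,c$. By Cartan's lemma, $\Theta(e_a,\bar e_b)e_c=\sum_{d\le r}s_{bd}e_d$ for $b\le r$, with $s$ symmetric. By (a) and (2.2), $s_{bd}(|e_b|^2+|e_d|^2)=0$. This proves (b). A direct computation shows that (b) implies $[L_a,\bar L_b]=0$ on $\Omega$.

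For test functions $f,\phi$,
$$\int\phi\,[L_a,L_b]f\,d\lambda=\lim\int(L^\varepsilon_b\phi\,L_a^\varepsilon f-L^\varepsilon_a\phi\,L^\varepsilon_bf)\,d\lambda_\varepsilon=0.$$
Thus $[L_a,L_b]=0$ on $\Omega$ as well. As $\Omega$ is flow-invariant, the $L_a$ and $\bar L_a$ act as commuting operators on restrictions of smooth functions to $\Omega$.

By (2.1), $L_cG_{ab}=-L_aG_{cb}$. Hence $L_c^2G_{ab}=-L_aL_cG_{cb}=0$ on $\Omega$, and by conjugation $\bar L_c^2G_{ab}=0$. So $G_{ab}$ is a polynomial of degree at most two along each orbit of $\operatorname{Re}L_c$ or $\operatorname{Im}L_c$ in $\Omega$. By Poincaré recurrence it is constant on almost every orbit. Continuity gives (c). ∎

Write $P=ee^*$, regarded for now as a function on $\mathcal E$.

**Lemma 3.2.** *For every $\varepsilon$, and for $B=P$ or $B=PhP$,*
$$\int\operatorname{tr}\big((g_\varepsilon-\omega)B\big)\,d\lambda=0.$$

*Proof.* For a real $(1,1)$-form $\theta$, let
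$$S_0(\theta)=\int\operatorname{tr}(\theta P)\,d\lambda=\lim\int\operatorname{tr}(\theta P_\varepsilon)\,d\mu_\varepsilon.$$
This positive current vanishes on $i\partial\bar\partial$-exact forms, and $S_0(\alpha)=0$ by (3.2). This proves the case $B=P$.

For a smooth compactly supported $\chi:[0,\infty)\to[0,1]$, put
$$S(\theta)=\int\chi(\operatorname{tr}G)\operatorname{tr}(\theta PhP)\,d\lambda=\int\chi(\operatorname{tr}G)\sum_{a,b}G_{ba}\,\theta(e_a,e_b)\,d\lambda.$$
If $\theta=i\partial\bar\partial f$, then $\theta(e_a,e_b)=\bar L_bL_af$, so $S(\theta)=0$ by Lemma 3.1(c). Also $0\le S\le C_\chi S_0$. Evaluate on Kähler forms in $\alpha+\delta[\omega]$ and let $\delta\to0$. This gives $S(\alpha)=0$, so $S(g_\varepsilon-\omega)=0$. Finally let $\chi\uparrow1$. ∎

**Proposition 3.3.** *We have*
$$\int\big(|A_\varepsilon|^2+Q(P_\varepsilon)\big)d\mu_\varepsilon=o(\varepsilon).\tag{3.5}$$
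*Moreover, $P_\varepsilon$ converges almost everywhere on $X$. For $\lambda$-almost every $e$, the limit at the base point of $e$ is $ee^*$.*

*Proof.* Put
$$a=\int\operatorname{tr}(Ph)\,d\lambda=\lim\int\operatorname{tr}(P_\varepsilon h)\,d\mu_\varepsilon,\qquad b=\int\operatorname{tr}(\omega PhP)\,d\lambda.$$
By (3.3) and lower semicontinuity,
$$0\le\limsup\frac1\varepsilon\int\big(|A_\varepsilon|^2+Q(P_\varepsilon)\big)d\mu_\varepsilon\le a-b.$$
For the reverse inequality, $g_\varepsilon\ge h/|P_\varepsilon|$ gives
$$\frac{|P-P_\varepsilon|^2}{|P_\varepsilon|}\le\operatorname{tr}\big(g_\varepsilon(P-P_\varepsilon)h(P-P_\varepsilon)\big)=\operatorname{tr}(g_\varepsilon PhP)-2\operatorname{tr}(Ph)+\operatorname{tr}(P_\varepsilon h).$$
Multiply by $w_\varepsilon=\min(1,\rho_\varepsilon/\rho)$, which tends to $1$ almost everywhere, and integrate against $\lambda$. By Lemma 3.2 and $w_\varepsilon\mu\le\mu_\varepsilon$,
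$$0\le\limsup\int w_\varepsilon\frac{|P-P_\varepsilon|^2}{|P_\varepsilon|}\,d\lambda\le b-2a+a=b-a.$$
Hence $a=b$, which proves (3.5). Cauchy–Schwarz then gives $\int w_\varepsilon|P-P_\varepsilon|\,d\lambda\to0$, and a subsequence converges almost everywhere. ∎

From now on $P$ denotes this limit on $X$.

**Proposition 3.4.** *$P$ agrees almost everywhere with a smooth $D$-parallel tensor of rank $m$.*

*Proof.* Since $\nabla^{g_\varepsilon}P_\varepsilon=0$, we have $D_uP_\varepsilon=\sum_aA_\varepsilon(u,e_a)\otimes\bar e_a$ for $u\in T$ and a $g_\varepsilon$-unitary frame $e$. Thus
$$|DP_\varepsilon|\le C|A_\varepsilon|(\tau_\varepsilon/\varepsilon)^{1/2}|P_\varepsilon|^{1/2}.$$
By (3.2) and (3.5), $\int|DP_\varepsilon|\,|P_\varepsilon|^{-1/2}\rho_\varepsilon\,\omega^n\to0$.

Work in a real coordinate box. By Fubini and Fatou, on almost every segment parallel to an axis there is a subsequence along which:

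- $\log\rho_\varepsilon$ is bounded in $W^{1,1}$, hence uniformly bounded;
- $\int|DP_\varepsilon|\,|P_\varepsilon|^{-1/2}dt\to0$;
- $P_\varepsilon\to P$ almost everywhere.

In a $D$-parallel frame on the segment, the square root of the matrix norm of $P_\varepsilon$ has variation tending to zero. So $P_\varepsilon$ is bounded, and its own variation tends to zero. Hence $P$ agrees almost everywhere on the segment with a parallel tensor.

By Fubini again, for almost every pair $(x,y)$, $P(y)$ is the parallel transport of $P(x)$ along the coordinate staircase path from $x$ to $y$. Fixing a suitable $x$ shows that $P$ has a smooth representative, and then $DP=0$.

Let $k$ be its rank. Then $F=\operatorname{im}P$ is a $D$-parallel, hence holomorphic, subbundle. It has a parallel metric $\gamma$ dual to $P$.

At a point where $P_\varepsilon\to P$, take $v\in F$ and extend $\gamma(\cdot,v)$ to a covector $\ell$. Then
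$$|v|^2_\gamma=\ell(v)\le|\ell|_{P_\varepsilon}|v|_{g_\varepsilon},\qquad|\ell|_{P_\varepsilon}\to|v|_\gamma.$$
So $\liminf|v|_{g_\varepsilon}\ge|v|_\gamma$. By Fatou and Lemma 3.2,
$$\int\operatorname{tr}((\omega-\gamma)B)\,d\mu\ge0$$
for every semipositive linear combination $B$ of $P$ and $PhP$. This integral equals $m-k$ for $B=P$, and $b-a=0$ for $B=PhP$. Taking $B=P$, and then $B=C\,PhP-P$ with $C$ large, gives $k=m$. ∎

## 4. The isometric splitting

**Lemma 4.1.** *The connection $D|_F$ is flat.*

*Proof.* By Lemma 3.1, $q|_F=0$ and $\Theta(u,\bar w)v=0$ for $u,v,w\in F$. Since $D|_F$ is the Chern connection of $\gamma$, its curvature has type $(1,1)$. This settles the case $m=n$, so suppose $m<n$.

Put $\delta_\varepsilon=\varepsilon/\tau_\varepsilon$. Then $P_\varepsilon\ge\delta_\varepsilon h^{-1}$, so $\delta_\varepsilon\to0$ almost everywhere. From $Q(P_\varepsilon-\delta_\varepsilon h^{-1})\ge0$ we get
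$$Q(P_\varepsilon)/\delta_\varepsilon\ge2Q(P_\varepsilon,h^{-1})-\delta_\varepsilon Q(h^{-1}).$$
By (3.2), (3.5) and Cauchy–Schwarz, $\int(Q(P_\varepsilon)/\delta_\varepsilon)^{1/2}d\mu_\varepsilon\to0$. Fatou's lemma gives $Q(P,h^{-1})\le0$.

By Lemma 2.1, $Q(v,\bar v,w,\bar w)=0$ for all $v\in F$ and $w\in T$, and hence $Q(v,\cdot,\cdot,\cdot)=0$. So (2.2) gives
$$h(\Theta(u,\bar w)v,y)=-h(\Theta(u,\bar y)v,w)\qquad(v\in F;\ u,w,y\in T).$$
The right side vanishes if $w\perp_hF$, because $\Theta$ preserves $F$. For such $w$ we get $\Theta(u,\bar w)|_F=0$. Taking $\gamma$-adjoints gives $\Theta(w,\bar u)|_F=0$. The remaining case $u,w\in F$ was noted above. ∎

On $\widetilde X$ we now have a parallel $\gamma$-unitary frame $v_1,\dots,v_m$ of $F$. These vector fields are holomorphic and commute. They are bounded, hence complete.

Let $v$ be one of them, with complex flow $\phi_z$, and choose local coordinates with $v=\partial_1$. The equation $Dv=0$ reads
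$$\partial_1h_{i\bar l}+\partial_ih_{1\bar l}=0.\tag{4.1}$$
For $f=|v|_h^2$, this equation and its conjugate give
$$\partial_1f=0,\qquad\partial_1\partial_{\bar1}h_{i\bar l}=\partial_i\partial_{\bar l}f.$$
So, for $0\ne w\in T\widetilde X$, the positive function $z\mapsto|d\phi_z(w)|^2$ on $\mathbb C$ has $\partial_z\partial_{\bar z}$ equal to the constant $\partial\bar\partial f(w,\bar w)$. Taking means over large circles shows that this constant is nonnegative. Thus every $|v_a|_h^2$ is plurisubharmonic.

Their sum $\operatorname{tr}(Ph)$ descends to $X$, so it is constant, and each $|v_a|_h^2$ is pluriharmonic. The function $|d\phi_z(w)|^2$ is therefore positive and harmonic, hence constant. So the flows preserve $h$.

By (4.1), the forms $\beta_a=h(\cdot,v_a)$ are now holomorphic. They have unitary monodromy and $X$ is Kähler, so they are closed: for $n\ge2$, Stokes' theorem gives $\int_X\sum d\beta_a\wedge d\bar\beta_a\wedge\omega^{n-2}=0$.

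The functions $h(v_a,v_b)$ are both holomorphic and antiholomorphic, hence constant. We may therefore rechoose the $v_a$ to be $h$-unitary. Write $\beta_a=dz_a$ and $Y=\{z_1=\dots=z_m=0\}$. The flows give a holomorphic isometry $\mathbb C^m\times Y\to\widetilde X$. This proves Theorem A(1).

## 5. Compactness of the flat leaves

The deck group $\Gamma$ preserves $F$ and $F^\perp$. It is thus a discrete subgroup of $(\mathbb C^m\rtimes U(m))\times I$, where $I$ is the Lie group of holomorphic isometries of $(Y,h_Y)$. Let $\Gamma_Y$ be its image in $I$.

**Proposition 5.1.** *$\Gamma_Y$ is discrete.*

The proof adapts ideas of Nadel [Na] and Wu–Zheng [WZ].

*Proof.* We use Auslander's theorem [Ra, Theorem 8.24]: if a discrete subgroup of a Lie group is projected to the quotient by a closed connected solvable normal subgroup, the closure of its image has solvable identity component. Apply this to $\mathbb C^m$. Since $U(m)$ is compact, the identity component of $\overline{\Gamma_Y}$ is solvable.

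Suppose it is nontrivial. The last nonzero term $\mathfrak a$ of the derived series of its Lie algebra is abelian and normalized by $\Gamma_Y$. Let $\xi_1,\dots,\xi_r$ be a basis of $\mathfrak a$, viewed as real holomorphic Killing fields on $Y$.

*Step 1: invariant metrics.* Average $\omega|_{\{z\}\times Y}$ over $|z|\le R$. These averages are uniformly equivalent to $h_Y$ and have bounded derivatives of all orders. A subsequence converges as $R\to\infty$ to a Kähler form $\omega_Y$. It is $\overline{\Gamma_Y}$-invariant, since a fixed Euclidean motion changes the ball by a fraction $O(1/R)$ of its volume.

Replace $\omega$ by $\omega_{\mathbb C^m}+\omega_Y$ and solve (3.1) again. By the Omori–Yau maximum principle, (3.1) has only one bounded solution on $\widetilde X$. So $\varphi_\varepsilon$ is invariant under translations and under $\overline{\Gamma_Y}$. Thus $g_\varepsilon=\omega_{\mathbb C^m}+k_\varepsilon/\varepsilon$, where $k_\varepsilon$ is a $\overline{\Gamma_Y}$-invariant Kähler metric on $Y$. By (3.1) and (3.2),
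$$\operatorname{Ric}(k_\varepsilon)=\varepsilon\omega_Y-k_\varepsilon,\qquad\int\operatorname{tr}_{k_\varepsilon}(\varepsilon\omega_Y)\,d\mu_\varepsilon\to0.\tag{5.1}$$

The ratio $k_\varepsilon^\nu/\omega_Y^\nu$ equals $\rho_\varepsilon$ times a constant with positive limit. Also $\operatorname{tr}_{\omega_Y}k_\varepsilon$ is bounded in $L^1(X)$. By Fatou, for almost every $y$, some subsequence of $k_\varepsilon(y)$ converges to a positive definite form $k_0(y)$.

*Step 2: the section $s=\xi_1^{1,0}\wedge\dots\wedge\xi_r^{1,0}$ is not identically zero.* Choose such a point $y$ in the open set where $\dim\mathfrak a\cdot y$ is maximal. If $\xi\in\mathfrak a$ vanishes at $y$, then $\nabla\xi(y)$ kills $\mathfrak a\cdot y$ and has image in $\mathfrak a\cdot y$. Being skew-symmetric with square zero, it vanishes, so $\xi=0$. Hence the $\xi_j(y)$ are independent over $\mathbb R$.

For $\xi\in\mathfrak a$, the form $\iota_\xi\operatorname{Ric}(k_\varepsilon)$ is a constant multiple of $d(\operatorname{div}_{k_\varepsilon}J\xi)$. This divergence is $\mathfrak a$-invariant, so the two-form $\operatorname{Ric}(k_\varepsilon)$ vanishes on $\mathfrak a\cdot y$. By (5.1), $\mathfrak a\cdot y$ is isotropic for $k_0(y)$, hence totally real. Thus $s(y)\ne0$.

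*Step 3: a contradiction.* The group $\Gamma_Y$ multiplies $s$ by constants, so $d\log|s|^2_{k_\varepsilon}$ descends to $X$. The Bochner inequality and (5.1) give, in the sense of distributions,
$$\Delta_{k_\varepsilon}\log|s|_{k_\varepsilon}^2\ge r-\operatorname{tr}_{k_\varepsilon}(\varepsilon\omega_Y).$$
Integrating against $\mu_\varepsilon$ gives $0\ge r-o(1)$, which is absurd. ∎

*End of the proof of Theorem A.* The group $\Gamma_Y$ acts properly discontinuously on $Y$, and $X$ is compact. So the kernel of $\Gamma\to\Gamma_Y$ acts cocompactly on $\mathbb C^m$. By Bieberbach's theorem, its translations form a lattice $\Lambda$. The linear parts of $\Gamma$ in $U(m)$ preserve $\Lambda$, so they form a finite group. After passing to finite index, $\Gamma$ acts on $\mathbb C^m$ through a translation homomorphism $t:\Gamma\to\mathbb C^m$.

Choose a subgroup $\Lambda'$ of the finitely generated group $t(\Gamma)$ such that $\Lambda\cap\Lambda'=0$ and $\Lambda+\Lambda'$ has finite index. Put $\Gamma_1=t^{-1}(\Lambda')$. Then $\Lambda\times\Gamma_1$ has finite index in $\Gamma$, and $\Gamma_1$ injects into $\Gamma_Y$. An element of $\Gamma_1$ fixing $y\in Y$ has finite order, so its translation part is zero. It then fixes $(0,y)$ and is trivial. We obtain a finite étale cover $X'$ of $X$ and a flat principal bundle
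$$X'=(\mathbb T\times Y)/\Gamma_1\longrightarrow N=Y/\Gamma_1.$$

The manifold $N$ is compact Kähler of dimension $\nu$, and $h_Y$ has $H\le0$. So $K_N$ is nef and $N$ has no rational curves. Since $K_{X'}$ is the pullback of $K_N$, we have $K_N^\nu>0$. Hence $K_N$ is big [DP] and $N$ is projective. A projective manifold of general type without rational curves has ample canonical bundle [DT, Lemma 2.1].

Suppose $X$ is projective. The forms $dz_a$ descend to $X'$, so $\mathbb T\to\operatorname{Alb}(X')$ has finite kernel. Poincaré reducibility gives a $\mathbb T$-equivariant map from $X'$ to a quotient of $\mathbb T$ by a finite group. If $N'$ is a component of a fibre, then $\mathbb T\times N'\to X'$ and $N'\to N$ are finite étale. This proves (2).

Semiampleness and Kodaira dimension are invariant under finite étale covers, so $K_X$ is semiample and $\kappa(X)=\nu$. Since $H_h$ vanishes on $F$, we have $r_h\le\nu$. The Kähler–Einstein metric of $N$ lifts to the unique complete metric on $Y$ with $\operatorname{Ric}=-1$. Its product with the Euclidean metric therefore descends to $X$, and has $\operatorname{Ric}\le0$. If $h$ is Kähler, $\operatorname{Ric}(h)$ has rank at most $\nu$ by (1), and rank $\nu$ somewhere because $\alpha^\nu\ne0$. ∎

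## 6. Families of flats

From now on $g$ is a real-analytic Kähler metric with $H\le0$, connection $\nabla$ and curvature $R$. We identify $T$ with the real tangent bundle. A *$k$-flat* is a holomorphic isometric immersion $\mathbb C^k\to X$, with $k\geq1$.

**Lemma 6.1.** *Let $F:\mathbb C^k\to X$ be holomorphic with bounded differential. Then $\nabla dF=0$, $H$ vanishes on $\operatorname{im}dF$, and bounded holomorphic sections of $F^*T$ are parallel. The first two conclusions also hold for a holomorphic isometric immersion of a Euclidean ball.*

*Proof.* For a constant vector $\xi$ and a holomorphic section $s$,
$$\partial_\xi\partial_{\bar\xi}|s|^2=|\nabla_\xi s|^2-R(F_\xi,\bar F_\xi,s,\bar s).$$
For $s=F_\xi$, the function $|s|^2$ is bounded and subharmonic on each line in the direction $\xi$, hence constant on it. For an isometric immersion it is constant by assumption. So $\nabla_\xi F_\xi=0$ and the curvature term vanishes. Polarization gives $\nabla dF=0$. Lemma 2.1 now gives $R(F_\xi,\bar F_\xi,s,\bar s)\le0$ for every $s$, and the same argument applies to any bounded $s$. ∎

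Let $\pi:E_k\to X$ be the bundle of unitary $k$-frames $e:\mathbb C^k\to T_x$. The quotient $\mathrm{Gr}_k=E_k/U(k)$ is the complex Grassmann bundle. We write a tangent vector $Y$ to $E_k$ as
$$(a,b)=(\pi_*Y,\nabla_Ye)\in T_x\oplus\operatorname{Hom}(\mathbb C^k,T_x),$$
and use the metric $|a|^2+|b|^2$.

For $z\in\mathbb C^k$, let $\Phi_z(e)$ be the parallel transport of $e$ along $t\mapsto\exp(t\,ez)$, $0\le t\le1$. This is the time-one map of an analytic vector field depending real-linearly on $z$. Hence $\|d\Phi_z\|\le C\exp(C|z|)$.

Let $\Sigma_k\subset E_k$ be the set of $e$ for which $\exp\circ\, e$ is a $k$-flat. By Lemma 6.1, every flat arises this way, and $\Phi$ restricts to an action of $\mathbb C^k$ on $\Sigma_k$.

### Real-analytic preliminaries

Call a subset of a compact real-analytic manifold *Zariski closed* if it is the common zero set of global real-analytic functions. The set $\Sigma_k$ is Zariski closed. We use three standard facts.

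**(F1)** This topology is Noetherian, and a proper closed subset of an irreducible closed set has smaller dimension [Fr, WB]. For irreducible $M$, the differentials of its equations have maximal rank on a nonempty Zariski open subset. That subset is a manifold of dimension $\dim M$. By Cramer's rule, its tangent spaces are spanned by finitely many global analytic vector fields.

For a closed set $A$, let $A^0$ be the union of these open parts of its components, with the intersections of distinct components removed. Analytic diffeomorphisms preserving $A$ preserve $A^0$.

**(F2)** A submanifold that is a difference of Zariski closed sets is semianalytic. It has finite volume [Fe, 3.4.8], and it meets a small coordinate ball in finitely many components [BM]. Every sequence in it has a subsequence that is Cauchy for the inner metric. The last assertion follows from the decomposition [Ku] into finitely many pieces on which inner and outer distances are comparable.

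**(F3)** A closed complex analytic subset of a compact complex manifold is Zariski closed, being the zero set of a coherent real-analytic ideal [Ca].

Let $\mathcal R_k\subset\Sigma_k$ be the Zariski closure of the union of the supports of all finite $\mathbb C^k$-invariant measures on $\Sigma_k$. It is nonempty whenever $\Sigma_k$ is, since $\Sigma_k$ is compact and $\mathbb C^k$ is abelian. The groups $\mathbb C^k$ and $U(k)$ preserve $\mathcal R_k$. Being divisible, they preserve each irreducible component.

Fix a component $M$ and put $M^0=M\cap\mathcal R_k^0$. For $e\in M^0$ define complex subspaces
$$V_e=\operatorname{span}_{\mathbb C}\{a:(a,b)\in T_eM^0\},\qquad B_e=\operatorname{im}e+\sum_{(a,b)\in T_eM^0}\operatorname{im}b.$$
Note that $\operatorname{im}e\subset V_e$.

**Lemma 6.2.** *For $e\in M^0$, $v,v'\in\operatorname{im}e$ and $s,s',s''\in V_e$,*
$$R(s,\bar v)v'=R(v,\bar s)v'=0,\qquad R(v,\bar s,s',\bar s'')=0.\tag{6.1}$$

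*Proof.* Fix a unit vector $\xi\in\mathbb C^k$. The function
$$c(e)=\max\{-R(e\xi,\overline{e\xi},a,\bar a):(a,b)\in T_eM^0,\ |a|^2+|b|^2=1\}$$
is continuous, bounded and nonnegative on $M^0$.

For $Y\in T_eM^0$, the section $s_Y(\zeta)=\pi_*d\Phi_{\zeta\xi}Y$ along the flat line $f(\zeta)=\pi\Phi_{\zeta\xi}e$ is holomorphic, being the derivative of a family of holomorphic maps. It grows at most exponentially. Let $\mathcal V\subset f^*T$ be the holomorphic subbundle generically spanned by these sections. Let $\sigma$ be a nonzero wedge of $\operatorname{rank}\mathcal V$ of them. Curvature decreases in subbundles and $f^*T$ is seminegative, so
$$\partial_\zeta\partial_{\bar\zeta}\log|\sigma|^2\ge-\operatorname{tr}_{\mathcal V}R(f',\bar f')\ge c(\Phi_{\zeta\xi}e).$$
Since $\log|\sigma|\le C(1+|\zeta|)$, Jensen's formula gives $\int_{|\zeta|<r}c(\Phi_{\zeta\xi}e)=O(r)$. The averages over large discs thus tend to zero. By dominated convergence, $\int_{M^0}c\,d\lambda=0$ for every finite invariant measure $\lambda$.

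So $c$ vanishes on a Zariski dense subset of $M^0$. By (F1), the condition $c=0$ is Zariski closed in $M^0$, so $c\equiv0$. Now (6.1) follows from Lemma 2.1, polarization in $v$, and the Kähler symmetries. ∎

**Lemma 6.3.** *On $TM^0$,*
$$d\Phi_z(a,b)=U_z(a+bz,b),\tag{6.2}$$
*where $U_z$ is parallel transport. The action preserves the volume of $M^0$. Also $(w,0)\in T_eM^0$ for every $w\in B_e$; in particular $B_e\subset V_e$.*

*Proof.* Put $(a(t),b(t))=d\Phi_{tz}(a,b)$ and $v=ez$. Along the orbit,
$$\nabla_ta=bz,\qquad\nabla_tb=\big(R(v,\bar a)-R(a,\bar v)\big)e=0$$
by (6.1). This gives (6.2).

Let $N_z(a,b)=(bz,0)$, and let $\eta_e$ be a unit top multivector of $T_eM^0$. The Jacobian of $\Phi_{tz}|_{M^0}$ at $e$ is the norm of $(1+tN_z)_*\eta_e$, which is a polynomial in $t$. If this polynomial were nonconstant at some point, the Jacobian would tend to infinity on an open set. Its integral is always $\operatorname{vol}(M^0)<\infty$, so this would contradict Fatou's lemma.

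Thus the Jacobian is $1$, and $N_z$ preserves $T_eM^0$. Finally, $(ez,0)$ is tangent to the orbit of $e$. ∎

Let $l=\max_{M^0}\dim B_e$. Call $M$ *parallel* if $l=k$. Let $M^1\subset M^0$ be the Zariski open set where $\dim B_e=l$ and the map $(a,b)\mapsto b$ on $T_eM^0$ has its maximal rank $r$. Let $\Pi\subset TM^1$ be the kernel of this map.

**Lemma 6.4.** *The distribution $\Pi$ is integrable. For $e\in M^1$, every unitary frame of $B_e$ extending $e$ belongs to $\mathcal R_l$.*

*Proof.* For vector fields $Y,Y'$ on $M^1$, write $b_Y=\nabla_Ye$. Then
$$\nabla_Yb_{Y'}-\nabla_{Y'}b_Y-b_{[Y,Y']}=R(\pi_*Y,\pi_*Y')e.\tag{6.3}$$
By (6.1), the right side takes values in $V_e^\perp$. If $Y,Y'\in\Pi$, then $b_{[Y,Y']}$ takes values in $B_e\cap V_e^\perp=0$. So $\Pi$ is integrable. Its leaves are isometrically immersed in $X$ by $\pi$.

Now take $Y\in\Pi$, and take a local field $Y'$ with $[Y',\Pi]\subset\Pi$. Equation (6.3) gives $\nabla_Yb_{Y'}\perp V_e$. The fields $b_{Y'}z$ and $ez$ are tangent to the leaves by Lemma 6.3, so they are parallel for the induced metric of each leaf. This has two consequences.

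First, $|b|^2$ is a transverse metric invariant under the holonomy of $\Pi$. Let $\lambda_M$ be the product of its transverse volume with the volume of the leaves. Every vector field tangent to the leaves and parallel on them preserves $\lambda_M$.

Second, on each leaf $B$ is spanned by parallel fields, and this space of fields is stable under $J$. Their flows give holomorphic isometric immersions of small balls of $\mathbb C^l$, tangent to $B$. These are totally geodesic by Lemma 6.1. By analytic continuation of the exponential map, they extend to $l$-flats.

Hence
$$S=\{\hat e\in E_l:\ \hat e\text{ extends some }e\in M^1,\ \operatorname{im}\hat e=B_e\}$$
lies in $\Sigma_l$, and $S$ is locally invariant under $\mathbb C^l$. It is a principal $U(l-k)$-bundle over $M^1$. Trivialize it locally by frames parallel on the leaves. The first consequence then shows that the local action preserves $\lambda_M\times\text{Haar}$.

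It remains to pass from local to global invariance. Let $\widehat M\subset\Sigma_l$ be the Zariski closure of $S$. It is $\mathbb C^l$-invariant, by analytic continuation in $z$. By (F1), $S$ is Zariski open in $\widehat M$. Thus $S\cap\widehat M^0$ is dense, in the usual topology, both in $S$ and in the invariant manifold $\widehat M^0$.

On $\widehat M^0$ consider the smooth quadratic forms
$$|a|^2+t\sum_{i\le k}|\nabla\hat e_i|^2+\sum_{i,j>k}|\langle\nabla\hat e_i,\hat e_j\rangle|^2.$$
The coefficient of $t^r$ in their determinant is a smooth section of the square of the density bundle. On $S$ it is, up to a constant, the square of $\lambda_M\times\text{Haar}$. Its Lie derivatives along the action therefore vanish on all of $\widehat M^0$. Its square root is an invariant measure, finite by (F2), whose support contains $S$. ∎

**Lemma 6.5.** *If $M$ is parallel, then $W=M/U(k)$ is a complex analytic subset of $\mathrm{Gr}_k$. The set $W^0=M^0/U(k)$ is dense in $W$, and is a horizontal complex submanifold of $\mathrm{Gr}_k$.*

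*Proof.* For $(a,b)\in T_eM^0$, the vector $(0,b)$ is now tangent to the $U(k)$-orbit. Hence $TM^0=\Pi\oplus\mathfrak u(k)$. So $W^0$ is horizontal, and is locally isometric to the leaves of $\Pi$. By (6.2), each $\Phi_z$ preserves $\Pi$ and its metric.

*Step 1: invariant compact sets.* For $x\in W^0$, let $\delta(x)\in(0,\infty]$ be the supremum of the radii on which the exponential map of $W^0$ at $x$ is defined. This function is continuous, and closed balls of smaller radius about $x$ are compact. Its lift to $M^0$ is $\Phi$-invariant. By the last assertion of (F2), the invariant sets $K=\{\delta\ge\delta_0\}\subset M^0$ are compact for $\delta_0>0$. Their interiors exhaust $M^0$.

*Step 2: complexification.* The map $\Psi(e,t)=\pi(\exp^\Pi_et)$ is real-analytic near the zero section of $\Pi$. It extends to a real-analytic map near the zero section of $\Pi\otimes\mathbb C$, holomorphic on the fibres. For some $\delta_1>0$, the extension is defined near the compact set
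$$K'=\{(e,t):e\in K,\ t\in\Pi_e\otimes\mathbb C,\ |t|\le\delta_1\}.$$
The lifted action $(\Phi_z,d\Phi_z)$ preserves $K'$. It also preserves the product of the volume of $M^0$ with Lebesgue measure in the fibres.

For $(e,t)\in K'$, put
$$F_e(z,t)=\Psi(\Phi_ze,d\Phi_zt).$$
This map is holomorphic in $t$. For real $t$ it equals $\pi\Phi_z(\exp^\Pi_et)$, which is holomorphic in $z$. By the identity theorem it is holomorphic in $(z,t)$. Its first derivatives are bounded, since $K'$ is compact and invariant.

Lemma 6.1 gives $\nabla_z\partial_tF_e=0$, hence $\nabla_t\partial_zF_e=0$. So the frame $\Xi(e,t)=\partial_zF_e(0,t)$ is parallel in $t$. In particular it is unitary, and it lies in $\Sigma_k$ by Lemma 6.1. The map $\Xi$ is continuous and equivariant. Pushing forward the invariant measure shows that $\Xi(e,t)\in\mathcal R_k$ for $e\in\operatorname{int}K$.

For small $t$, it follows that $\Xi(e,t)$ stays in $M^0$ and is tangent to $\Pi$. Since $\pi\Xi(e,\cdot)=\Psi(e,\cdot)$ is holomorphic, $\pi_*\Pi_e$ is a complex subspace. Therefore $W^0$ is a complex submanifold.

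*Step 3: the closure.* We use an argument of Diederich and Fornæss [DF]. In a small coordinate ball $U\subset\mathrm{Gr}_k$, write $W=\{p(x,\bar x)=0\}$, with $p(x,\bar y)$ convergent on $U\times U$. Let $O$ be one of the finitely many components of $W^0\cap U$. Since $O$ is a connected complex manifold, $p(x,\bar y)=0$ on $O\times O$. Put
$$O'=\{x\in U:p(x,\bar y)=0\ \ \forall y\in O\},\qquad O''=\{y\in O':p(x,\bar y)=0\ \ \forall x\in O'\}.$$
These are closed complex analytic subsets of $U$, and $O\subset O''\subset W$. An irreducible component of $O''$ containing $O$ has the same real dimension as $W$. By (F1), its intersection with $W^0$ is dense in it.

Thus the closure of $W^0$ is locally a finite union of complex analytic sets. By (F3) and the irreducibility of $M$, this closure is all of $W$. ∎

Let $\mathcal W$ be the finite collection of the sets $W$ arising from the parallel components of $\mathcal R_1,\dots,\mathcal R_n$.

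**Proposition 6.6.** *For every $e\in\mathcal R_k$, the plane $\operatorname{im}e$ is contained in a plane belonging to some $W\in\mathcal W$.*

*Proof.* The $k$-planes with this property form a complex analytic subset of $\mathrm{Gr}_k$, by Remmert's proper mapping theorem. By (F3), their frames form a Zariski closed subset of $E_k$.

Use downward induction on $k$. A parallel component has the property by definition, and for $k=n$ every component is parallel. For any other component $M$, we have $l>k$. Lemma 6.4 and the induction hypothesis give the property on $M^1$, hence on its Zariski closure $M$. ∎

## 7. Proof of Theorem B

Let $Z\subset X$ be the union of the projections of the $W\in\mathcal W$. It is a closed complex analytic set. By Proposition 6.6, it contains $\pi(\mathcal R_1)$.

**(1)** Let $F$ be a nonconstant holomorphic map from a torus. By Lemma 6.1, $\nabla dF=0$. Choose a constant vector $\xi$ with $|F_\xi|=1$. The map $F_\xi$ pushes Haar measure to an invariant measure on $\Sigma_1$. Hence the image of $F$ lies in $Z$.

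If $X$ is not of general type, Theorem A shows that it is covered by images of positive-dimensional tori, so $Z=X$.

Conversely, suppose $Z=X$. Then some $W$ projects onto $X$, and $W^0\to X$ is a local isometry. On an open subset of $X$, the tautological planes thus form a parallel distribution with flat leaves. So $\operatorname{Ric}(g)^n=0$ there, and everywhere by analyticity. Since $K_X$ is nef, it is not big.

**(2)** If a $k$-flat exists, then $\mathcal R_k\ne\emptyset$. By Proposition 6.6, some $W\in\mathcal W$ lies in $\mathrm{Gr}_{k'}$ with $k'\ge k$. Let $W'$ be a connected component of the last nonempty term of
$$W\supset\operatorname{Sing}W\supset\operatorname{Sing}\operatorname{Sing}W\supset\cdots.$$
It is a compact complex manifold.

The singular points of a complex analytic set are exactly those where it is not a smooth real submanifold. Since the $\Phi_z$ are diffeomorphisms of $E_{k'}$, the frames over $W'$ form an invariant set. Whitney's condition (a) shows that, at a general point, the tangent space of $W'$ lies in a limit of tangent spaces of $W^0$. Hence $W'$ is horizontal.

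It follows that $W'\to X$ is a holomorphic immersion, so the induced Kähler metric has $H\le0$. The tautological bundle is a parallel subbundle of $TW'$ of rank $k'$, with flat leaves. It lies in the kernel of the Ricci form, so $\nu(W')\le\dim W'-k'$. Theorem A, applied to $W'$, gives a holomorphically and isometrically immersed flat torus of dimension at least $k'$. It is totally geodesic in $X$ by Lemma 6.1.

**(3)** If $X$ is not hyperbolic, Brody's theorem [Br] gives a nonconstant entire curve with bounded derivative. By Lemma 6.1 it is a $1$-flat after rescaling, and (2) gives a torus. A nonconstant map from a torus forces $Z\ne\emptyset$, by (1). If $Z\neq\emptyset$, then $X$ contains a flat and is not hyperbolic. The last assertion holds because a positive-dimensional image of a torus is never of general type.

**(4)** Write $T(r)=T_f(r,X)$, $A(r)=rT'(r)$ and $G_r(z)=\log^+\big(r/\max(1,|z|)\big)$. Since $|f'|^2$ is subharmonic, $T(r)\ge cr^2$ for large $r$. By Borel's lemma, $T'\le T^{5/4}$ and $A'\le A^2$ outside a set of finite measure. We take $r$ outside this set, so that $A\le CT^{7/4}$.

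Let $\mathrm{II}$ be the second fundamental form of the curve, defined away from the zeros of $f'$. The Gauss equation and Jensen's formula give
$$\int G_r\big(|\mathrm{II}|^2+|H(f')|\big)f^*g\le C\log\frac{A'(r)}r+C=o(T).\tag{7.1}$$
Cauchy–Schwarz gives
$$\int|dG_r|_{f^*g}\,f^*g\le C(A\log r)^{1/2}=o(T).\tag{7.2}$$

Weight the Liouville measure of the surface $(\{f'\ne0\},f^*g)$ by $G_r$, normalize it, and push it to $E_1$. Let $\lambda$ be any weak limit of these probability measures as $r\to\infty$. It is $U(1)$-invariant, and by (7.1) it is supported in $\{H=0\}$.

The geodesic field of the surface preserves Liouville measure, and differs from that of $X$ by $O(|\mathrm{II}|)$. Integrate by parts; small circles around the zeros of $f'$ contribute nothing in the limit. By (7.1) and (7.2), $\lambda$ is invariant under the geodesic flow $\Phi_t$. By $U(1)$-invariance, it is also invariant under $\Phi_{it}$.

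The bracket of the generators of these two flows is a constant multiple of the vertical vector $R(v,\bar v)v$. By Lemma 2.1, it vanishes on $\operatorname{supp}\lambda$. So the flows commute on this closed invariant set. For $v$ in it, $s+it\mapsto\pi\Phi_s\Phi_{it}v$ is holomorphic with unit speed.

Thus $\lambda$ is an invariant measure on $\Sigma_1$, and its projection to $X$ is supported in $Z$. As this holds for every limit, $T_f(r,X\setminus U)/T(r)\to0$. ∎
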